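# The monostatic cross section determines a planar obstacle up to translation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the recovery of a planar sound-soft obstacle from its monostatic cross section, that is, from the intensity of the wave sent back toward the transmitter. We prove that these phaseless data, known on an arbitrary interval of wave numbers, determine the obstacle up to a translation. The boundary is only assumed to be Lipschitz, and the obstacle need not be convex or connected. If it has at most $g$ components, then $72g^2+1$ aspect angles, fixed in advance, are enough. The proof combines a low frequency expansion, an estimate for orthogonal harmonic polynomials and an argument on the Schottky double of the exterior domain.

## 1. Introduction

In this paper, we prove a global uniqueness theorem for phaseless inverse obstacle backscattering in the plane. The transmitter and the receiver lie in the same direction far from an unknown sound-soft obstacle, and only the intensity of the echo is recorded. Translating the obstacle does not change this intensity. We show that there is no other ambiguity.

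The measured quantity is the cross section used in radar and sonar. In particular, our model describes the scattering of TM-polarized waves by perfectly conducting cylinders. Two difficulties occur together. The far field is known in only one direction for each incident wave, so the classical arguments based on Rellich's lemma [3] do not apply. In addition, the phase is missing.

Even with the phase, recovery from backscattering data is described in [13] as a long-standing open problem. The high frequency asymptotics of Majda [14] determine a smooth strictly convex obstacle, and they do so up to translation if the phase is dropped. Kress and Rundell [10] obtained local results near the disk. Christiansen [1] determined certain real-analytic obstacles from data with phase in one or two directions. Recently, Li, Liu and Shi [13] and Li and Liu [12] recovered convex obstacles together with their boundary conditions.

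The translation invariance of phaseless data was discussed in [9]. Shin [17] recovered the radius of a ball from phaseless backscattering data, and Li, Liu and Wang [11] developed a high frequency method for polyhedral obstacles. Other phaseless approaches enlarge the experiment, using superposed plane waves [19] or a reference scatterer [6]. Analyticity in the frequency was used by Klibanov [8] to retrieve the phase for potentials. We also mention that one plane wave at one frequency need not determine an obstacle, even from its full far field [20]. We know of no earlier uniqueness theorem for the monostatic cross section of a general nonconvex obstacle.

Our method works at low frequency. Expansions in powers of $k$ and $\log k$ are well known in the plane, see [2]. We use them to show that the unknown phase factor is common to all spectral components of the echo. Each component carries a few coefficients of the harmonic polynomials that are orthogonal for the capacitary energy. The matrix of this energy consists of the generalized Pólya–Szegő tensors of Munnier and Ramdani [16]. We remove the phase by letting the degree tend to infinity and comparing with the Bergman polynomials of the obstacle, whose use in shape recovery is developed in [5]. The last part of the proof uses the Schottky double, a standard tool for multiply connected domains [4]. It also uses the triangular relation between polarization tensors and conformal maps, known for one component from [7, 16].

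Section 2 formulates the problem. Section 3 derives the identity satisfied by the phase, and Section 4 computes the low frequency expansions. The main theorem is stated and proved in Section 5. Section 6 discusses what remains open.

## 2. The problem statement

We identify $x\in\mathbb R^2$ with $z\in\mathbb C$. An *obstacle* is a nonempty bounded Lipschitz open set $O$ whose exterior $\Omega=\mathbb C\setminus\overline O$ is connected. Its boundary $\Gamma$ consists of finitely many disjoint Jordan curves.

Let $k>0$ and $d=(\cos\theta,\sin\theta)$, and put $e_\theta(x)=e^{ikx\cdot d}$. The scattered wave is the outgoing solution of
$$
\Delta u+k^2u=0\ \text{ in }\Omega,\qquad u=-e_\theta\ \text{ on }\Gamma .
$$
Its far field is defined by $u(r\hat x)=e^{ikr}r^{-1/2}\big(u^\infty(\hat x;d,k)+O(r^{-1})\big)$. The *monostatic cross section* is
$$
\sigma(\theta,k)=2\pi\,|u^\infty(-d;d,k)|^2 .
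$$
It is real-analytic in $k>0$, because the cut-off resolvent continues meromorphically [18] and has no positive poles by Rellich's lemma.

**Problem.** Let $\Theta$ be a set of angles and let $\mathcal I\subset(0,\infty)$ be a nonempty open interval. Determine $O$, up to translation, from the values of $\sigma$ on $\Theta\times\mathcal I$.

**Definition 2.1.** A finite set $\Theta$ is *admissible* if no nonzero trigonometric polynomial $\sum_\nu c_\nu e^{i\nu\theta}$ with at most $|\Theta|$ terms vanishes on $\Theta$.

**Remark 2.1.** If $\omega/\pi$ is irrational, then $\{\theta_0+j\omega:0\le j<n\}$ is admissible, by the Vandermonde determinant. Hence every arc contains admissible sets of every size. Almost every $n$-tuple is admissible as well, since it only has to avoid the zeros of countably many nonzero analytic determinants.

**Remark 2.2.** Some condition on $\Theta$ is needed. Suppose that $\Theta\subset\theta_0+(\pi/m)\mathbb Z$. Take an obstacle that is invariant under rotation by $2\pi/m$ and has no mirror symmetry. Its mirror image in the line of angle $\theta_0$ has cross section $\sigma(2\theta_0-\theta,k)$, which equals $\sigma(\theta,k)$ for $\theta\in\Theta$.

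We will compare two obstacles $O$ and $\tilde O$. A tilde marks the objects attached to $\tilde O$, and $\delta X=\tilde X-X$ for any such object $X$. After a common dilation, both obstacles have diameter less than $1$. Then
$$
V_0\psi(x)=-\int_\Gamma\log|x-y|\,\psi(y)\,ds(y)
$$
is a coercive isomorphism from $H^{-1/2}(\Gamma)$ onto $H^{1/2}(\Gamma)$, see [15, Chapter 8]. Let $\langle\cdot,\cdot\rangle$ be the bilinear pairing of these spaces. Put
$$
Q(u,w)=\langle V_0^{-1}u,\bar w\rangle,\qquad h_m=\frac{z^m}{m!},\quad h_{-m}=\bar h_m\ \ (m\ge0),\qquad Q_{mn}=Q(h_n,h_m).
$$
The form $Q$ is positive definite on harmonic polynomials. The probability measure $\mu=V_0^{-1}1/Q_{00}$ is the equilibrium measure of $\overline O$. We translate each obstacle so that
$$
\int z\,d\mu=\int z\,d\tilde\mu=0. \tag{2.1}
$$
Both obstacles then lie in the unit disk.

## 3. An identity for the phase

This section shows that $\log k$ can be treated as a variable independent of $k$, and that the unknown phase does not depend on it.

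Put $\kappa=ik/2$ and $L(k)=i\pi/2-\log(k/2)-\gamma$, where $\gamma$ is Euler's constant. The series for the Hankel function gives
$$
\frac{\pi i}{2}H_0^{(1)}(k|x|)=L(k)J_0(k|x|)+\big[-J_0(k|x|)\log|x|+\eta(k^2|x|^2)\big], \tag{3.1}
$$
where $\eta$ is a real entire function with $\eta(0)=0$. Let $V=V(\kappa)$ be the boundary operator whose kernel is the bracket evaluated at $x-y$. It is symmetric, it is even and entire in $\kappa$, and $V(0)=V_0$. So it is invertible for small $\kappa$ and positive for small real $k$.

Since $e_\theta=\exp\big(\kappa(ze^{-i\theta}+\bar ze^{i\theta})\big)$, we have
$$
e_\theta=\sum_{m\in\mathbb Z}\kappa^{|m|}h_m^\kappa e^{-im\theta},\qquad h_m^\kappa=\sum_{l\ge0}\frac{\kappa^{2l}z^{m+l}\bar z^{\,l}}{(m+l)!\,l!}\quad(m\ge0).
$$
The function $h_{-m}^\kappa$ is obtained by exchanging $z$ and $\bar z$. Define $T:\ell^2(\mathbb Z)\to H^{1/2}(\Gamma)$ and $T':H^{-1/2}(\Gamma)\to\ell^2(\mathbb Z)$ by
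$$
Ty=\sum_n\kappa^{|n|}y_nh_n^\kappa,\qquad (T'\psi)_m=(-\kappa)^{|m|}\langle\psi,h^\kappa_{-m}\rangle .
$$
The $h^\kappa_m$ decay factorially, so $T$ also acts on bounded sequences. Averaging $e^{ik(x-y)\cdot d}$ over $\theta$ shows that $TT'$ has kernel $J_0(k|x-y|)$.

Let $K=T'V^{-1}T$. Its entries are
$$
K_{mn}=(-\kappa)^{|m|}\kappa^{|n|}G_{mn},\qquad G_{mn}=\langle V^{-1}h_n^\kappa,h^\kappa_{-m}\rangle .
$$
Near $\kappa=0$, $G(\kappa)$ is an even holomorphic family of compact operators with $G(0)=(Q_{mn})$. Moreover,
$$
K_{-n,-m}(\kappa)=K_{mn}(-\kappa)=(-1)^{m+n}K_{mn}(\kappa). \tag{3.2}
$$
For small real $k$ we have $T'=T^*$, and hence $K\ge0$.

For a matrix $M$ with summable entries, write
$$
\mathcal B[M]=\sum_{m,n}(-1)^mM_{mn}e^{i(m-n)\theta}.
$$
Fix $\theta$. For an independent complex variable $L$, define
$$
\mathcal A(\kappa,L)=\langle(V+LTT')^{-1}e_\theta,e_\theta\rangle=\mathcal B\big[K(I+LK)^{-1}\big]. \tag{3.3}
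$$
For small $k>0$ the inverses exist at $L=L(k)$, since $K\ge0$ and $L(k)$ is not real. The scattered wave is then the single layer potential with kernel (3.1) and density $-(V+L(k)TT')^{-1}e_\theta$. Thus $\sigma=\pi^2k^{-1}|\mathcal A(\kappa,L(k))|^2$. Conjugation changes $(\kappa,L(k))$ into $(-\kappa,L(k)-i\pi)$, so
$$
\sigma(\theta,k)=\frac{\pi^2}{k}\,\mathcal A(\kappa,L(k))\,\mathcal A(-\kappa,L(k)-i\pi). \tag{3.4}
$$

At $\kappa=0$ the first inverse in (3.3) equals
$$
V_0^{-1}-\frac{L}{1+LQ_{00}}\,V_0^{-1}1\otimes V_0^{-1}1 .
$$
This is rational in $L$ and bounded for large $L$. The Neumann series therefore gives
$$
\mathcal A(\kappa,L)=\sum_{j\ge0}\mathcal A_j(L)\kappa^j,\qquad \mathcal A_0(L)=\frac{Q_{00}}{1+LQ_{00}},
$$
with rational coefficients $\mathcal A_j$. The series converges near $(0,0)$. It also converges, with bounded sum, on a set of the form $|L|\ge L_0$, $|\kappa|\le c/|L|$.

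Now assume that $\sigma(\theta,\cdot)=\tilde\sigma(\theta,\cdot)$ on $\mathcal I$, and hence on $(0,\infty)$. By (3.4), the function
$$
\tilde{\mathcal A}(\kappa,L)\tilde{\mathcal A}(-\kappa,L-i\pi)-\mathcal A(\kappa,L)\mathcal A(-\kappa,L-i\pi)=\sum_jF_j(L)\kappa^j
$$
vanishes at $(ik/2,L(k))$ for small $k>0$. If $F_j$ were its first nonzero coefficient, Cauchy's estimates would give $|F_j(L(k))|\le Ck|L(k)|^{j+1}$. This is impossible for a nonzero rational function, because $|L(k)|\sim\log(1/k)$. So every $F_j$ vanishes.

The quotient $\rho=\tilde{\mathcal A}/\mathcal A$ is a formal power series in $\kappa$ whose coefficients are rational in $L$. We have just proved that
$$
\rho(\kappa,L)\,\rho(-\kappa,L-i\pi)=1 .
$$
Using this identity twice gives $\rho(\kappa,L)=\rho(\kappa,L-2\pi i)$. A periodic rational function is constant, so $\rho$ does not depend on $L$. Taking $L=0$ shows that $\rho$ is holomorphic near $\kappa=0$. Its constant term $\tilde{\mathcal A}_0/\mathcal A_0$ tends to $1$ as $L\to\infty$. Hence $\rho(0)=1$ and $\tilde Q_{00}=Q_{00}$.

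For small $k>0$, the identity $\tilde{\mathcal A}=\rho(\kappa)\mathcal A$ extends to all $L$ by meromorphic continuation. Let $E_\lambda$ be the orthogonal projection onto $\ker(K-\lambda)$. By (3.3),
$$
\mathcal A=\mathcal B[K]-L\sum_{\lambda>0}\frac{\lambda^2\,\mathcal B[E_\lambda]}{1+L\lambda}.
$$
Here $\sum_\lambda\lambda^2|\mathcal B[E_\lambda]|<\infty$ by the Cauchy–Schwarz inequality, since $K$ maps bounded sequences into $\ell^2$. The residue at $L=-1/\lambda$ is $\mathcal B[E_\lambda]$. Comparing residues, and values at $L=0$, we obtain the following result.

**Proposition 3.1.** *Suppose that $\sigma(\theta,\cdot)=\tilde\sigma(\theta,\cdot)$ on $\mathcal I$ for some $\theta$. Then $\tilde Q_{00}=Q_{00}$. Moreover, there is a function $\rho$, holomorphic near $0$ with $\rho(0)=1$, such that at this angle*
$$
\mathcal B[\tilde K]=\rho(\kappa)\,\mathcal B[K],\qquad \mathcal B[\tilde E_\lambda]=\rho(\kappa)\,\mathcal B[E_\lambda]
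$$
*for all small $k>0$ and all $\lambda>0$.*

## 4. The spectral projections at low frequency

Let $P^N$ be the $Q$-orthogonal projection onto the harmonic polynomials of degree at most $N$, and write $P^Nh_n=\sum_{|m|\le N}P^N_{mn}h_m$. Put $p_0=1$. For $j\ge1$, define
$$
p_j=h_j-P^{j-1}h_j=h_j+\sum_{q=1}^{j-1}\big(a_{j,q}h_{j-q}+b_{j,q}h_{-(j-q)}\big)+\text{const},\qquad p_{-j}=\bar p_j .
$$
Polynomials $p_j$ with different values of $|j|$ are $Q$-orthogonal.

We call the numbers $a_{j,q},b_{j,q}$ with $j>q$ the *coefficients of depth $q$*. The symbol $\mathcal R_{<q}$ stands for a polynomial, the same for every obstacle, in the coefficients of depth less than $q$ and their conjugates.

Let $U$ be the matrix whose columns are the $p_j$ in the basis $(h_m)$, and let $I_N$ be the coordinate projection onto $|m|\le N$. Then $P^N=UI_NU^{-1}$, and $U-I$ strictly lowers the degree. Expanding $U^{-1}$ in powers of $U-I$ gives
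$$
P^N_{m,m+q}=-a_{m+q,q}+\mathcal R_{<q}\qquad(1\le m\le N<m+q). \tag{4.1}
$$

**Lemma 4.1.** *Fix $N\ge0$. For small complex $\kappa\ne0$, the operator $K$ has no spectrum on the circle $|\zeta|=|\kappa|^{2N+1}$. The Riesz projection $\Pi^N$ for the spectrum outside this circle extends holomorphically to $\kappa=0$, has rank $2N+1$ and has the symmetries (3.2). With $\Lambda=\Pi^N-I_N$ and $d_m=\big||m|-N-\tfrac12\big|$, we have*
$$
|\Lambda_{mn}|\le C_N|\kappa|^{d_m+d_n}\qquad\text{for all }m,n, \tag{4.2}
$$
$$
\Lambda_{mn}=\kappa^{|n|-|m|}\big(P^N_{mn}+O(\kappa)\big)\qquad\text{for }|m|\le N<|n|, \tag{4.3}
$$
$$
\Lambda_{mn}=-\sum_{l=\pm(N+1)}\Lambda_{ml}\Lambda_{ln}+O(\kappa^{d_m+d_n+2})\qquad\text{for }|m|,|n|\le N. \tag{4.4}
$$

*Proof.* Let $D=\operatorname{diag}(\kappa^{|m|})$ and $W=\operatorname{diag}((-\kappa^2)^{|m|})$. Then $DK=WGD$. The operators $K$ and $WG$ are products of the same two factors in opposite orders, so they have the same nonzero spectrum.

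Split the indices into $X=\{|m|\le N\}$ and $Y=\{|m|>N\}$. On the circle,
$$
\zeta-WG=\begin{pmatrix}W_X&0\\0&\zeta\end{pmatrix}Z,\qquad
Z=\begin{pmatrix}\zeta W_X^{-1}-G_{XX}&-G_{XY}\\-\zeta^{-1}W_YG_{YX}&I-\zeta^{-1}W_YG_{YY}\end{pmatrix}.
$$
The diagonal entries of $\zeta W_X^{-1}$ and $\zeta^{-1}W_Y$ have modulus $|\kappa|^{2d_m}\le|\kappa|$. Since $Q_{XX}$ is invertible, so is $Z$, and
$$
Z^{-1}=\begin{pmatrix}-Q_{XX}^{-1}&-Q_{XX}^{-1}Q_{XY}\\0&I\end{pmatrix}+O(\kappa).
$$
Thus there is no spectrum on the circle, and $\Pi^N$ is holomorphic for small $\kappa\neq0$.

The operator $S=\zeta(\zeta-WG)^{-1}$ satisfies
$$
S=Z^{-1}\operatorname{diag}(\zeta W_X^{-1},I),\qquad S=I+\zeta^{-1}WGS .
$$
Hence the $(m,n)$ entry of $S-(I-I_N)$ is uniformly bounded. It gains a factor $|\kappa|^{2d_n}$ if $n\in X$, and a further factor $|\kappa|^{2d_m}$ if $m\in Y$.

Because $DK=WGD$, the entry $(I-\Pi^N)_{mn}$ is $\kappa^{|n|-|m|}$ times the mean of $S_{mn}$ over the circle. This gives (4.2). It also gives (4.3), since $Q_{XX}^{-1}Q_{XY}=(P^N_{mn})$. By (4.2), $\Pi^N\to I_N$ in norm, which proves the extension and the statement on the rank. The symmetries (3.2) pass to the resolvent and hence to $\Pi^N$.

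Finally, $(\Pi^N)^2=\Pi^N$ gives $\Lambda_{mn}=-\sum_l\Lambda_{ml}\Lambda_{ln}$ for $m,n\in X$. By (4.2), these entries are $O(\kappa^{d_m+d_n+1})$. Inserting this improved bound in the same sum proves (4.4). $\square$

We next expand
$$
R_N=\mathcal B[\Pi^N]=\sum_{q\ge0}R_{N,q}(\theta)\kappa^q,\qquad R_{N,0}=(-1)^N .
$$
Define numbers $\tau_q$ and sets of frequencies $\Sigma_{N,q}$ by
$$
\Big(\int e^{tz}d\mu\Big)^2=\sum_{q\ge0}\tau_qt^q,
$$
$$
\Sigma_{N,q}=\big\{\nu\in q+2\mathbb Z:\operatorname{dist}(\nu,\{0,\pm(2N+1)\})\le q\big\}.
$$
The set $\Sigma_{N,q}$ has at most $3q+1$ elements, whatever $N$ is, and $\Sigma_{0,q}\subset[-q,q]$.

**Proposition 4.1.**

*(i) The function $R_{N,q}$ is a trigonometric polynomial with frequencies in $\Sigma_{N,q}$.*

*(ii) The coefficients of $e^{-iq\theta}$ and $e^{iq\theta}$ in $R_{0,q}$ are $\tau_q$ and $\bar\tau_q$.*

*(iii) For $1\le q\le N$, the coefficients of $e^{-iq\theta}$ and $e^{-i(2N+2-q)\theta}$ in $R_{N,q}$ are, respectively,*
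$$
c_{N,q}=-2\sum_{j=N+1}^{N+q}(-1)^{j-q}a_{j,q}+\mathcal R_{<q},\qquad
c'_{N,q}=2(-1)^{N-q}b_{N+1,q}+\mathcal R_{<q}.
$$

*(iv) For $j\ge1$ and $w_j=p_je^{-ij\theta}+p_{-j}e^{ij\theta}$,*
$$
\mathcal B[K(I-\Pi^{j-1})]=\kappa^{2j}Q(w_j,w_j)+O(\kappa^{2j+1}).
$$

*Proof.* (i) By (4.2) and (3.2), the entry $\Lambda_{mn}$ contributes to $R_{N,q}$ only if $d_m+d_n\le q$ and $m-n\equiv q \pmod 2$. If $mn\ge0$, then $|m-n|\le d_m+d_n$. If $mn<0$, then $\big||m-n|-2N-1\big|\le d_m+d_n$.

(ii) The projection $\Pi^0$ has rank one, and $(-1)^m\Pi^0_{m0}=\Pi^0_{0,-m}$. Therefore
$$
R_0=(\Pi^0_{00})^{-1}\Big(\sum_n\Pi^0_{0n}e^{-in\theta}\Big)^2 .
$$
Now use (4.3) and $P^0_{0n}=\int h_n\,d\mu$.

(iii) By (3.2), the pairs $(m,n)$ and $(-n,-m)$ contribute equally to $R_N$. Up to this symmetry, the pairs with $n-m=q$ and $d_m+d_n\le q$ are those with $N-q<m\le N$. Thus $c_{N,q}=2\sum_{m=N-q+1}^N(-1)^mP^N_{m,m+q}$, and (4.1) gives the first formula.

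The pairs with $n-m=2N+2-q$ and $d_m+d_n\le q$ are
$$
(m,n)=\big(-(N+1-l),\,N+1-l'\big),\qquad l,l'\ge0,\quad l+l'=q .
$$
By (4.3), the two pairs with $ll'=0$ give the term containing $b_{N+1,q}$. By (4.4), (4.3) and (3.2), the other pairs give products of coefficients of depths $l$ and $l'$ or their conjugates. Both depths are then less than $q$.

(iv) Put $N=j-1$ and $y=(I-\Pi^N)v$, where $v_n=e^{-in\theta}$. By (3.2),
$$
\mathcal B[K(I-\Pi^N)]=\mathcal B[(I-\Pi^N)K(I-\Pi^N)]=\langle V^{-1}Ty,Ty\rangle .
$$
Lemma 4.1 gives $y_m=e^{-im\theta}+O(\kappa)$ uniformly for $|m|\ge j$, and
$$
\kappa^{|m|}y_m=-\kappa^j\sum_{n=\pm j}P^N_{mn}e^{-in\theta}+O(\kappa^{j+1})\qquad(|m|<j).
$$
Hence $Ty=\kappa^jw_j+O(\kappa^{j+1})$. The claim follows because $w_j$ is real. $\square$

## 5. The uniqueness of the obstacle

### 5.1 The main result

**Theorem 5.1.** *Let $O$ and $\tilde O$ be obstacles with at most $g$ components each. Let $\Theta$ be an admissible set with $|\Theta|\ge72g^2+1$. If $\sigma=\tilde\sigma$ on $\Theta\times\mathcal I$, then $\tilde O$ is a translate of $O$.*

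*In particular, the cross section on any arc of angles and any interval of wave numbers determines an obstacle up to translation among all obstacles.*

The last assertion follows from the first one and Remark 2.1. The estimate below is what allows us to remove the phase. It says that, along a sequence of degrees, the leading coefficients of $p_j$ behave like those of a translated monomial $(z+a)^j/j!$.

**Lemma 5.1.** *For every $s\ge1$ there are a constant $C$ and an infinite set $\mathcal N$ of integers $N\ge s$ such that, for both obstacles,*
$$
\Big|a_{j,q}-\frac{a_{j,1}^{\,q}}{q!}\Big|\le\frac CN\qquad(N\in\mathcal N,\ \ N<j\le N+s,\ \ 1\le q\le s).
$$

*Proof.* Let $\|\cdot\|$ be the norm of $L^2(O)$, and let $\Phi u$ be the vector of means of $u$ over the components of $O$. For harmonic polynomials, the norms of $H^{1/2}(\Gamma)$ and $H^1(O)$ are equivalent. The coercivity of $V_0$ and Poincaré's inequality then give
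$$
Q(u,u)\asymp\|\nabla u\|^2+|\Phi u|^2 . \tag{5.1}
$$

Let $B_n$ be the monic holomorphic polynomials orthogonal in $L^2(O)$, and let $\beta_n=\|B_n\|$. Since $O$ lies in the unit disk, $\beta_n\le\|zB_{n-1}\|\le\beta_{n-1}$. The zeros of $B_n$ lie in the closed unit disk, since moving an outside zero to the nearest point of the disk would decrease the norm.

For $j\ge1$, let $A_j$ be the primitive of $B_{j-1}/\beta_{j-1}$ that vanishes at $0$. Put
$$
v_j=\Phi A_j,\qquad D_j=\det\Big(I+\sum_{l=1}^jv_lv_l^*\Big).
$$
Because $O$ contains a disk, $|B_{j-1}|/\beta_{j-1}\le C^j$ on the unit disk. So $D_j$ is nondecreasing and grows at most exponentially.

The polynomial $p_j$ minimizes $Q(u,u)$ over all $u$ of the form $h_j$ plus a harmonic polynomial of lower degree. We test with
$$
u=\frac{\beta_{j-1}}{(j-1)!}\Big(A_j+\sum_{l<j}\xi_lA_l\Big).
$$
By (5.1), the monic polynomial $f=(j-1)!\,\partial_zp_j$ satisfies
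$$
\begin{aligned}
\frac{\|f\|^2}{\beta_{j-1}^2}&\le C\min_\xi\Big(1+|\xi|^2+\Big|v_j+\sum_{l<j}\xi_lv_l\Big|^2\Big)\\
&=C\Big(1+v_j^*\Big(I+\sum_{l<j}v_lv_l^*\Big)^{-1}v_j\Big)=C\,\frac{D_j}{D_{j-1}} .
\end{aligned}
$$

The sequence $D_j\tilde D_j$ grows at most exponentially. Hence $D_{N+s}\tilde D_{N+s}/(D_N\tilde D_N)$ is bounded on an infinite set $\mathcal N$. Each one-step ratio is at least $1$. Therefore $\|f\|\le C\beta_{j-1}$ for both obstacles whenever $N\in\mathcal N$ and $N<j\le N+s$.

For such $j$, put $n=j-1$ and write $f=B_n+\sum_{l\ge1}\alpha_lB_{n-l}$. Then $|\alpha_l|\le C\beta_n/\beta_{n-l}\le C$. Let $-t_n$ be the mean of the zeros of $B_n$, so that $|t_n|\le1$. All zeros are bounded by $1$, so the coefficient of $z^{n-q}$ in $B_n$ is $(nt_n)^q/q!+O(n^{q-1})$. The terms $\alpha_lB_{n-l}$ contribute only $O(n^{q-1})$ to this coefficient.

On the other hand, the coefficient of $z^{n-q}$ in $f$ is $a_{j,q}\,n!/(n-q)!$. Thus $a_{j,q}=t_n^q/q!+O(1/n)$ for $1\le q\le s$, which proves the lemma. $\square$

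### 5.2 The proof of Theorem 5.1

We keep the normalization (2.1) and prove that $O=\tilde O$. Put $s=24g^2$, so that $|\Theta|\ge3s+1$.

**Step 1.** We first eliminate $\rho$. For small $k>0$, $\Pi^N$ is the sum of the $E_\lambda$ with $\lambda>|\kappa|^{2N+1}$. For $\theta\in\Theta$ and every $N$, Proposition 3.1 therefore gives
$$
\tilde R_N=\rho R_N,\qquad \mathcal B[\tilde K(I-\tilde\Pi^N)]=\rho\,\mathcal B[K(I-\Pi^N)]. \tag{5.2}
$$

Since $\rho(0)=1$, the second identity and Proposition 4.1(iv) show that $Q(w_j,w_j)$ is the same for both obstacles when $\theta\in\Theta$. This is a trigonometric polynomial with frequencies $0$ and $\pm2j$. Admissibility yields
$$
\delta\big(Q(p_j,p_j)\big)=\delta\big(Q(p_j,p_{-j})\big)=0\qquad(j\ge1). \tag{5.3}
$$

The first identity in (5.2) shows that $\tilde R_NR_0-R_N\tilde R_0$ vanishes on $\Theta$. By Proposition 4.1(i), its coefficient of $\kappa^q$ has frequencies in $\Sigma_{N,q}$, so it has at most $3q+1$ terms. Hence, for all $\theta$ and all $N$,
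$$
\tilde R_NR_0-R_N\tilde R_0=O(\kappa^{s+1}).
$$

Let $1\le q\le s$ and $N\ge q$. We extract the coefficients of $\kappa^qe^{-iq\theta}$ and $\kappa^qe^{-i(2N+2-q)\theta}$. The frequencies of $R_{N,l}$ satisfy $|\nu|\le l$ or $|\nu|\ge2N+2-l$, while those of $R_{0,q-l}$ satisfy $|\nu|\le q-l$. So only the extreme frequencies contribute. With $c_{N,0}=(-1)^N$, we obtain
$$
\sum_{l=0}^q\big(\tilde c_{N,l}\tau_{q-l}-c_{N,l}\tilde\tau_{q-l}\big)=0,\qquad
\sum_{l=1}^q\big(\tilde c'_{N,l}\,\overline{\tau_{q-l}}-c'_{N,l}\,\overline{\tilde\tau_{q-l}}\big)=0. \tag{5.4}
$$

**Step 2.** We prove by induction that, for $1\le q\le s$,
$$
\delta\tau_q=0,\qquad\delta a_{j,q}=\delta b_{j,q}=0\quad\text{for all }j>q. \tag{5.5}
$$
Assume this for all smaller depths. The terms $\mathcal R_{<q}$ are then the same for both obstacles. By (5.4) and Proposition 4.1(iii), for every $N\ge q$ we have $\delta b_{N+1,q}=0$ and
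$$
-2\sum_{j=N+1}^{N+q}(-1)^{j-q}\,\delta a_{j,q}=(-1)^N\delta\tau_q . \tag{5.6}
$$

If $q=1$, then $\delta\tau_1=0$ by (2.1), and (5.6) gives $\delta a_{j,1}=0$ for all $j>1$.

Let $q\ge2$. Since $\delta a_{j,1}=0$, Lemma 5.1 shows that each term on the left of (5.6) tends to $0$ as $N\to\infty$ in $\mathcal N$. Thus $\delta\tau_q=0$. Now (5.6) says that any $q$ consecutive terms of the sequence $(-1)^j\delta a_{j,q}$, $j>q$, have sum zero. This sequence is therefore $q$-periodic. It tends to zero on the full periods $N<j\le N+q$ with $N\in\mathcal N$, so it vanishes. This proves (5.5).

By (5.5), the moments $\int z^nd\mu$ agree for $n\le s$. The constant term of $p_j$ is fixed by $\int p_j\,d\mu=0$. Hence $\tilde p_j=p_j$ for $|j|\le s$. The Gram matrices of these polynomials are block diagonal, and they agree by (5.3) and $\delta Q_{00}=0$. Consequently,
$$
\delta Q_{mn}=0\qquad(|m|,|n|\le s). \tag{5.7}
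$$

**Step 3.** We attach meromorphic functions to each obstacle. For $n\in\mathbb Z$, let
$$
u_n(z)=h_n(z)+\int_\Gamma\log|z-y|\,(V_0^{-1}h_n)(y)\,ds(y).
$$
This function is harmonic in $\Omega$ and has zero trace. Since $\Gamma$ is Lipschitz, it tends to $0$ at $\Gamma$. We have $u_{-n}=\bar u_n$, and for $|z|>1$,
$$
u_n=h_n+Q_{0n}\log|z|-\frac12\sum_{m\ge1}(m-1)!\,\big(Q_{-m,n}z^{-m}+Q_{mn}\bar z^{-m}\big). \tag{5.8}
$$

By Koebe's theorem, $\Omega\cup\{\infty\}$ is conformally equivalent to a domain bounded by at most $g$ circles. Let $\mathcal X$ be its Schottky double, with antiholomorphic involution $\iota$. It is a compact Riemann surface of genus at most $g-1$.

By odd reflection, the differentials $\partial_zu_n\,dz$ extend meromorphically to $\mathcal X$. So do the functions $f_n=\partial_zu_n/\partial_zu_0$, and
$$
f_n\circ\iota=\overline{f_{-n}} . \tag{5.9}
$$

The differential $\partial_zu_0\,dz$ has simple poles at $\infty$ and $\iota(\infty)$ and no others. It therefore has at most $2g-2$ zeros. Let $n\ge1$. By (5.8), $f_n$ has a pole of order exactly $n$ at $\infty$, and $f_{-n}$ is finite there. By (5.9), $f_n$ is finite at $\iota(\infty)$. Its remaining poles have total order at most $2g-2$. Thus
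$$
\deg f_{\pm n}\le n+2g-2 . \tag{5.10}
$$
Moreover, (5.7) and (5.8) give, as $z\to\infty$,
$$
\tilde f_n-f_n=O(z^{n-s-1}),\qquad\tilde f_{-n}-f_{-n}=O(z^{-s-1})\qquad(1\le n\le s). \tag{5.11}
$$

**Step 4.** We show that the two exteriors are conformally equivalent. Put $r=2g$. Near $\infty$, the function $f_1$ is injective and $|f_r|\asymp|f_1|^{2g}$. Near any other pole of $f_1$, we have $|f_r|\le C|f_1|^{2g-2}$. So a point close to $\infty$ is the only point of $\mathcal X$ with its value of $(f_1,f_r)$.

It follows that $(f_1,f_r)$ maps $\mathcal X$ birationally onto an irreducible plane curve $F(x,y)=0$. By (5.10),
$$
\deg_xF=\deg f_r<4g,\qquad\deg_yF=\deg f_1<2g .
$$
In the same way, $(\tilde f_1,\tilde f_r)$ is birational onto its image.

By (5.10), the function $F(\tilde f_1,\tilde f_r)$ has fewer than $16g^2$ poles on $\tilde{\mathcal X}$. Each monomial of $F$, evaluated at $(f_1,f_r)$, has a pole of order less than $4g+4g^2\le8g^2$ at $\infty$. By (5.11),
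$$
F(\tilde f_1,\tilde f_r)=F(\tilde f_1,\tilde f_r)-F(f_1,f_r)=O(z^{8g^2-s-1})=O(z^{-16g^2-1}).
$$
This function has more zeros than poles, so it vanishes identically. Thus $\mathcal X$ and $\tilde{\mathcal X}$ are normalizations of the same curve. There is an isomorphism $\varphi:\mathcal X\to\tilde{\mathcal X}$ with $\tilde f_n\circ\varphi=f_n$ for $n=1,r$.

The point $\infty$ is the only pole of order $r$ of $f_r$, and the same holds for $\tilde f_r$. Hence $\varphi(\infty)=\infty$, and (5.11) with $n=1$ gives
$$
\varphi(z)=z+O(z^{-s}). \tag{5.12}
$$

For $n=1,r$, the function $\tilde f_{-n}\circ\varphi-f_{-n}$ is $O(z^{-s-1})$ and has fewer than $8g$ poles. So it vanishes too. By (5.9), the map $\tilde\iota\circ\varphi\circ\iota$ also pulls $(\tilde f_1,\tilde f_r)$ back to $(f_1,f_r)$, and therefore equals $\varphi$. Thus $\varphi$ maps the fixed curves of $\iota$ onto those of $\tilde\iota$. It restricts to a conformal map of $\Omega$ onto $\tilde\Omega$.

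**Step 5.** It remains to prove that $\varphi$ is the identity. Otherwise, by (5.12),
$$
\varphi(z)=z+\varepsilon z^{1-J}+O(z^{-J})\qquad\text{with }\varepsilon\ne0,\ J\ge2 .
$$
Let $1\le n<J$. The function $\tilde u_n\circ\varphi-u_n-(\delta Q_{0n}/Q_{00})u_0$ is harmonic in $\Omega$ and tends to $0$ at $\Gamma$. By (5.8), it tends to $-\delta Q_{0n}/Q_{00}$ at infinity. Being bounded, it extends harmonically across $\infty$, so it vanishes by the maximum principle. Hence $\delta Q_{0n}=0$ and $\tilde u_n\circ\varphi=u_n$.

By (5.8),
$$
\tilde u_n\circ\varphi=\tilde u_n+\frac{\varepsilon z^{n-J}}{(n-1)!}+O(|z|^{n-J-1}).
$$
Comparing coefficients, we find that for $1\le n<J$ and $|m|\le J-n$,
$$
\delta Q_{mn}\ne0\quad\text{if and only if}\quad m=n-J. \tag{5.13}
$$
The entries with $n<0$ are determined by $Q_{-m,-n}=\overline{Q_{mn}}$.

Suppose that $J=2N$. By (5.13), the matrices $(Q_{mn})_{|m|,|n|\le N}$ of the two obstacles differ exactly in the entries $(-N,N)$ and $(N,-N)$. Then $\tilde p_N=p_N$ and $\delta\big(Q(p_N,p_{-N})\big)=\delta Q_{-N,N}\ne0$. This contradicts (5.3).

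Suppose that $J=2N+1$. By (5.13), the matrix $M=(Q_{mn})_{|m|,|n|\le N}$ is the same for both obstacles, and the columns $(Q_{m,N+1})_{|m|\le N}$ differ exactly at $m=-N$. Therefore
$$
\delta b_{N+1,1}=-(M^{-1})_{-N,-N}\;\delta Q_{-N,N+1}\ne0,
$$
because $M$ is positive definite. This contradicts (5.5).

Hence $\varphi(z)=z$ on the connected set $\Omega$. It follows that $\Omega=\tilde\Omega$ and $O=\tilde O$. $\square$

**Remark 5.1.** The dependence of the number of angles on $g$ comes only from Step 4, which identifies the conformal type of the exterior. Step 5 needs only (5.3) and the coefficients of depth one, and four admissible angles already determine these.

## 6. Concluding remarks

We have proved that the intensity of the backscattered wave determines a planar sound-soft Lipschitz obstacle up to translation. Any frequency interval can be used, and the required number of aspect angles depends only on a bound for the number of components.

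The theorem is qualitative. It uses analytic continuation in the frequency and gives no stability estimate. We have not optimized the constant $72$, and we do not know whether the number of angles can be chosen independently of $g$.

The proof is two-dimensional. It depends on the logarithm in the fundamental solution and on conformal mapping. It does not settle the corresponding problem in three dimensions, and we have not treated sound-hard obstacles.
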